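\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\vol}{vol}

\title{Equilateral Sets of Polynomial Size in Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subset of a normed space is equilateral if all of its pairwise distances agree. Petty asked whether every $n$-dimensional normed space contains $n+1$ such points. The best general lower bound known to us, due to Swanepoel and Villa, is $\exp(c\sqrt{\log n})$, which grows more slowly than any power of $n$.

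We prove a polynomial bound: every $n$-dimensional normed space contains an equilateral set of at least $cn^{1/5}/\log^2 n$ points. More precisely, if $k\geq 4$ is a power of two and $n\geq Ck^4(k+m)\log^9 n$, then every continuous map from the space to $\R^m$ is constant on some equilateral set of $k$ points with unit side and centroid at the origin. Following Simon's product approach to Tverberg-type theorems, we use as configuration space a product of spheres, to which we add a simplex. The boundary conditions on the simplex come from optimal transport, together with a lower bound on the Gaussian measure gained by releasing one distance constraint.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Equilateral Sets in Normed Spaces}
A subset of a real normed space $X$ is \emph{equilateral} if any two of its points are at the same distance. Let $e(X)$ be the largest size of such a set. In 1971 Petty~\cite{Pe71} proved that $e(X)\leq 2^n$ when $\dim X=n$, and asked whether $e(X)$ is always at least $n+1$, its value for Euclidean space. This holds for $n\leq 3$~\cite{Pe71}, for $n=4$~\cite{Ma05}, and for special classes such as permutation-invariant norms~\cite{Ko14}. See~\cite{Sw18} for a survey, and~\cite{Ch26} for a recent development concerning $\ell_p^n$.

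For arbitrary norms it is not obvious that $e(X)$ tends to infinity with $n$. This was shown by Brass~\cite{Bra99} and Dekster~\cite{De00}, whose method gives $e(X)\geq c(\log n)^{1/3}$. They apply Brouwer's fixed point theorem inside a nearly Euclidean subspace provided by Dvoretzky's theorem. The strongest general bound that we know of is the following. Here and below, $c$ and $C$ denote positive absolute constants whose values may change from line to line.

\begin{theorem}[Swanepoel--Villa~\cite{SV08}]
\label{thm:SV}
Every $n$-dimensional normed space satisfies $e(X)\geq \exp(c\sqrt{\log n})$.
\end{theorem}

The proof uses a theorem of Alon and Milman~\cite{AM83}, by which $X$ has a subspace of dimension $\exp(c\sqrt{\log n})$ that is close to Euclidean space or to $\ell_\infty$. That dimension is optimal up to the value of $c$, as $\ell_p^n$ with $p=\sqrt{\log n}$ shows. Thus neither model space can give a polynomial bound. In particular, the recent improvement of Dvoretzky's theorem by Klartag and Moshe~\cite{KM26} does not remove this obstacle.

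\subsection{Borsuk--Ulam Theorems for Products}
Our argument does not look for a model subspace. Its topological starting point is the scheme used by Simon~\cite{Si26} for Tverberg-type theorems. There the configuration space is a product, each factor carries its own group, and the obstruction is shown to survive by the K\"unneth formula and the extraction of one monomial. The simplest case of the equivariant statement behind~\cite[Theorem 1.3]{Si26} says that every continuous map
\[S^{d}\times S^{2d}\times\cdots\times S^{2^{\ell-1}d}\rightarrow \R^d\]
is constant on some grid $\{\pm z_1\}\times\cdots\times\{\pm z_\ell\}$. As noted there, this case goes back to the index computations of~\cite{FH88,MVZ06}.

We index $k=2^\ell$ points by such a grid. The $\binom k2$ pairs then fall into $k-1$ perfect matchings, and the product of spheres makes the distance constant on each matching. One further factor, a simplex, makes the $k-1$ remaining values equal.

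\subsection{Statement of Results}

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k\geq 4$ be a power of two, let $m\geq 0$, and let $X$ be a real normed space of dimension $n\geq 2$ with
\[n\geq Ck^4(k+m)\log^9 n.\]
Then for every continuous map $f\colon X\rightarrow\R^m$ there are points $x_1,\ldots,x_k\in X$ such that
\[\|x_a-x_b\|=1\ \text{ for all } a\neq b,\qquad x_1+\cdots+x_k=0,\qquad f(x_1)=\cdots=f(x_k).\]
\end{theorem}

For Euclidean $X$ this is a known Knaster-type theorem for orbits of $\Z_2^\ell$, valid in a much smaller dimension (see~\cite[Theorem 1.2]{BK14}). A general normed space has no isometries to supply a configuration space of equilateral sets, and their existence is the main issue. Taking $f$ to be the norm gives the promised improvement of Theorem~\ref{thm:SV}.

\begin{corollary}
\label{cor:equilateral}
Every normed space $X$ of dimension $n\geq 2$ satisfies
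\[e(X)\geq \frac{c\,n^{1/5}}{\log^2 n}.\]
Moreover, an equilateral set of at least this size can be chosen so that all of its points are equidistant from its centroid.
\end{corollary}

Translates $x_a+A$ of a convex body $A$ pairwise touch exactly when the $x_a$ are at pairwise distance one in the norm with unit ball $A-A$. Corollary~\ref{cor:equilateral} therefore has the following consequence.

\begin{corollary}
Every convex body in $\R^n$, $n\geq 2$, has at least $cn^{1/5}/\log^2 n$ pairwise touching translates.
\end{corollary}

\begin{remark}
These results settle the polynomial form of Petty's question. They do not give a linear bound, and we have no reason to think that the exponent $1/5$ is optimal. When $m=0$ one could replace the spheres in our proof by a larger simplex, with one vertex for each pair of points. The spheres are what allow a map $f$ to be prescribed as well.
\end{remark}

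\section{Configuration-Space/Test-Map Scheme}
\label{sec:scheme}

\subsection{Proof Overview}
In this section we reduce Theorem~\ref{thm:main} to two statements. The first is a Borsuk--Ulam theorem with boundary conditions, proved in Section~\ref{sec:BU}. The second is the existence of a certain family of point configurations, which we call admissible.

To construct this family we need a simplex of configurations that all have diameter greater than one, although each vertex violates the bound on only one matching. Convexity will keep the other distances small. The difficulty is to keep the diameter large on the entire simplex. In Section~\ref{sec:gain} we show that the set of $k$-tuples of diameter at most one gains a great deal of Gaussian measure when a single constraint is released. In Section~\ref{sec:proofs} we couple the enlarged sets by optimal transport. Convex combinations of the coupled points remain spread out, so they are very unlikely to have diameter at most one.

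\subsection{Configuration Space}
Let $k=2^\ell\geq 4$, $G=\Z_2^\ell$ and $d=k-1+m$. Set
\[E=S^{n_1}\times\cdots\times S^{n_\ell},\qquad n_j=2^{j-1}d,\]
and let the $j$-th generator of $G$ act antipodally on the $j$-th factor. Let $\Delta$ be the $(k-2)$-dimensional simplex of probability vectors $t=(t_g)_{g\in G\setminus\{0\}}$, with trivial action. Our configuration space is $E\times\Delta$.

The group acts on tuples $x=(x_a)_{a\in G}\in X^G$ by $(h\cdot x)_a=x_{a+h}$. For $g\neq 0$ define the $G$-invariant seminorms
\[D_g(x)=\max_{a\in G}\|x_a-x_{a+g}\|\qquad\text{and}\qquad D(x)=\max_{g\neq 0}D_g(x).\]
Thus $D(x)$ is the diameter of $x$. We call a continuous map $x\colon E\times\Delta\rightarrow X^G$ an \emph{admissible family} if
\begin{enumerate}
\item[(A1)] $x(h\cdot z,t)=h\cdot x(z,t)$ for all $h\in G$;
\item[(A2)] $D_g(x(z,t))\leq 1$ whenever $t_g=0$;
\item[(A3)] $D(x(z,t))>1$ for all $(z,t)$.
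\end{enumerate}

\subsection{Target Space}
Let $U=\{(y_h)_{h\in G}\in(\R^d)^G\mid \sum_h y_h=0\}$, with $G$ again translating the indices. Our target is $U\times\Delta$, and we seek a preimage of $(0,o)$, where $o$ is the barycenter of $\Delta$.

\subsection{Test Map}
Let $x=x(z,t)$ be an admissible family, and let $\bar x$ denote the centroid of $x$. By (A3), the points $\hat x_a=(x_a-\bar x)/D(x)$ depend continuously on $(z,t)$. Put
\[H_h(z,t)=\Big(\big(\|x_h-x_{h+g}\|\big)_{g\neq 0},\ f(\hat x_h)\Big)\in\R^d\qquad (h\in G),\]
and define $F\colon E\times\Delta\rightarrow U$ and $\psi\colon E\times\Delta\rightarrow\Delta$ by
\[F_h=H_h-\frac1k\sum_{h'\in G}H_{h'},\qquad \psi_g=\frac{(D_g(x)-1)_+}{\sum_{g'\neq 0}(D_{g'}(x)-1)_+}.\]
The denominator is positive by (A3). By (A1), $F$ is equivariant and $\psi$ is invariant. By (A2), $\psi_g(z,t)=0$ whenever $t_g=0$.

If $F(z,t)=0$, then $\|x_h-x_{h+g}\|=D_g(x)$ for all $h$ and $g\neq0$, and $f(\hat x_h)$ does not depend on $h$. If also $\psi(z,t)=o$, then every $D_g(x)$ equals $D(x)$. We have shown the following.

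\begin{proposition}
\label{prop:reduction}
If $x$ is an admissible family and $(F,\psi)(z,t)=(0,o)$, then the $k$ points $\hat x_a(z,t)$ satisfy the conclusion of Theorem~\ref{thm:main}.
\end{proposition}

\section{A Borsuk--Ulam Statement with Boundary Conditions}
\label{sec:BU}

\begin{proposition}
\label{prop:BU}
Let $F\colon E\times\Delta\rightarrow U$ be continuous and equivariant. Let $\psi\colon E\times\Delta\rightarrow\Delta$ be continuous and invariant, with $\psi_g(z,t)=0$ whenever $t_g=0$. Then $(F,\psi)$ takes the value $(0,o)$.
\end{proposition}

\begin{proof}
All cohomology has $\Z_2$ coefficients. The quotient $M=E/G$ is a product of real projective spaces, so
\[H^*(M)=\Z_2[w_1,\ldots,w_\ell]/(w_1^{n_1+1},\ldots,w_\ell^{n_\ell+1}).\]
The representation $U$ contains each non-trivial character of $G$ exactly $d$ times. Hence the top Stiefel--Whitney class of the bundle $E\times_GU\rightarrow M$ is
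\[w=\prod_{\alpha\in\Z_2^\ell\setminus\{0\}}(\alpha_1w_1+\cdots+\alpha_\ell w_\ell)^d.\]
In the lexicographic order with $w_\ell>\cdots>w_1$, exactly $2^{j-1}$ of these linear forms have leading term $w_j$. The leading monomial of the product is therefore $w_1^{n_1}\cdots w_\ell^{n_\ell}$, and so $w\neq 0$. This is the monomial used in the proof of~\cite[Theorem 1.3]{Si26}.

Let $P=M\times\Delta$ and $\partial P=M\times\partial\Delta$. The map $F$ induces a section of the pullback bundle over $P$, and $\psi$ descends to $P$. Let $O_1$ be the open set where the section is non-zero, and let $O_2=\psi^{-1}(\Delta\setminus\{o\})$, which is open and contains $\partial P$. The class $w\times 1$ vanishes on $O_1$, so it lifts to some $\widetilde w\in H^*(P,O_1)$.

Let $\theta$ generate $H^{k-2}(\Delta,\Delta\setminus\{o\})\cong H^{k-2}(\Delta,\partial\Delta)$. The straight-line homotopy from $\psi$ to the projection $P\rightarrow\Delta$ maps $\partial P$ into $\partial\Delta$. Thus $\psi^*\theta\in H^*(P,O_2)$ restricts to $1\times\theta\in H^*(P,\partial P)$. It follows that $\widetilde w\smile\psi^*\theta\in H^*(P,O_1\cup O_2)$ restricts to $w\times\theta\in H^*(P,\partial P)$, which is non-zero by the K\"unneth formula. Hence $O_1\cup O_2\neq P$.
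\end{proof}

\section{Gaussian Measure of Tuples of Diameter One}
\label{sec:gain}

We write $|\cdot|$ for the Euclidean norm, $\gamma$ for the standard Gaussian measure in any dimension, and $\phi$ for its density. For a closed convex set $A$ with non-empty interior, $\gamma_A$ is the normalized restriction of $\gamma$ to $A$, and $T(A)$ is the barycenter of $\gamma_A$.

\subsection{Choice of Position}
We use two classical facts about a normed space of dimension $N\geq2$ (see~\cite{Pi89} or~\cite[Chapters 6 and 7]{AGM15}). Given an inner product, let $Z$ be a standard Gaussian vector and $\|\cdot\|_*$ the dual norm.
\begin{itemize}
\item The $MM^*$-estimate: for some inner product, $\E\|Z\|\cdot\E\|Z\|_*\leq CN\log N$.
\item The low $M^*$-estimate: for any inner product, there is a subspace of dimension $\lceil N/2\rceil$ on which $|x|\leq CN^{-1/2}\,\E\|Z\|_*\cdot\|x\|$.
\end{itemize}
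Let $n=\lceil N/2\rceil$ and assume that $n\geq4$. Rescaling the inner product does not change $\E\|Z\|\cdot\E\|Z\|_*$, so we may arrange that the coefficient of $\|x\|$ in the second estimate is $\sqrt n/2$. Then $\E\|Z\|\leq C\log n$, and by Jensen's inequality this mean does not increase on passing to a subspace. Thus every $N$-dimensional normed space has a subspace which can be identified with $\R^n$ in such a way that
\begin{equation}
\label{eq:position}
|x|\leq\tfrac12\sqrt n\,\|x\|\qquad\text{and}\qquad R:=\E\|Z\|\leq C\log n.
\end{equation}
For the rest of this section we work in such a space, with unit ball $B$. We note that
\begin{equation}
\label{eq:consequences}
R\geq 1,\qquad \|x\|\leq 2R|x|,\qquad \vol(B)\geq R^{-n}.
\end{equation}
The first bound follows from~\eqref{eq:position} and $\E|Z|\geq\sqrt n/2$. The second holds because $R\geq\E|\langle Z,y\rangle|\geq|y|/2$ whenever $\|y\|_*=1$. For the third, Markov's inequality gives $\gamma(2RB)\geq 1/2$, so $\vol(2RB)\geq\frac12(2\pi)^{n/2}\geq 2^n$.

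Let $k\geq4$ and
\[K=\{x\in(\R^n)^k\mid \|x_a-x_b\|\leq 1\text{ for all }a,b\}.\]
Let $K'$ be defined by the same constraints except the one for the pair $\{1,2\}$, and put $\Lambda=\gamma(K')/\gamma(K)$. The goal of this section is the following estimate.

\begin{proposition}
\label{prop:gain}
We have $\displaystyle\log\Lambda\geq\frac{cn}{R^4k^3\log^3k}$.
\end{proposition}

The idea is as follows. If $\Lambda$ is small, then the Gaussian barycenter of the region available to one point hardly moves when another point is resampled. It then stays almost fixed even after all of the points have been replaced. This is impossible, because the new points can be translated together by a small vector at little cost in probability.

\subsection{Gaussian Barycenters}
By the Brascamp--Lieb inequality~\cite{BL76}, the restriction of any translate of $\gamma$ to a convex body has covariance matrix at most $I$.

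\begin{lemma}
\label{lem:barycenter}
Let $A$ be a convex body contained in a translate of $B$.
\begin{enumerate}
\item[(a)] If $A'\subset A$ is a convex body, then $|T(A')-T(A)|^2\leq 2\log\big(\gamma(A)/\gamma(A')\big)$.
\item[(b)] If $0<\eta\leq 1/2$, $\delta>0$ and $u\in\R^n$, then
\[\vol\big\{v\in\delta B\ \big|\ |T(A+v)-u|\leq\tfrac12\eta\delta\sqrt n\big\}\leq(10\,\delta\sqrt\eta)^n.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Hessian of $s\mapsto\log\int e^{\langle s,y-T(A)\rangle}d\gamma_A(y)$ is the covariance of a translate of $\gamma$ restricted to $A$, so it is at most $I$. This function and its gradient vanish at $0$, so it is at most $|s|^2/2$. Restricting the integral to $A'$ and applying Jensen's inequality gives
\[\frac{\gamma(A')}{\gamma(A)}\,e^{\langle s,T(A')-T(A)\rangle}\leq e^{|s|^2/2}.\]
Now take $s=T(A')-T(A)$.

(b) The measure $\gamma_{A+v}$ is the translate by $v$ of the measure on $A$ with density proportional to $\phi(y)e^{-\langle y,v\rangle}$. Hence $v\mapsto T(A+v)$ has derivative $I-\Sigma_v$, where $\Sigma_v$ is the covariance of $\gamma_{A+v}$. We have $0\leq\Sigma_v\leq I$. Also $\operatorname{tr}\Sigma_v\leq n/4$ by~\eqref{eq:position}, so at most $n/2$ eigenvalues of $\Sigma_v$ exceed $1/2$.

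The map $v\mapsto T(A+v)+\eta v$ therefore has a positive definite derivative, with determinant at least $\eta^{n/2}2^{-n}$. In particular it is injective. By~\eqref{eq:position} it sends the set in question into the Euclidean ball of radius $\eta\delta\sqrt n$ about $u$, whose volume is at most $(5\eta\delta)^n$. The claim follows by change of variables.
\end{proof}

\subsection{Random Tuples}
For a tuple $W$ of points and $r\geq1$, let
\[Q_r(W)=\bigcap_{w\in W}(w+rB)\qquad\text{and}\qquad Q(W)=Q_1(W).\]
If $W$ has diameter at most one, then its centroid is an interior point of $Q(W)$, so $Q(W)$ is a convex body.

Let $Y=(Y_1,\ldots,Y_k)$ have law $\gamma_K$, and let $Y_{-i}$ be the tuple obtained by deleting $Y_i$. Given $Y_{-i}$, the point $Y_i$ has law $\gamma_{Q(Y_{-i})}$. On tuples $W$ of diameter at most one, $Y_{-i}$ has the positive density $\gamma(Q(W))/\gamma(K)$ with respect to $\gamma$. So for any measurable assignment $W\mapsto A(W)\subset\R^n$,
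\begin{equation}
\label{eq:ratio}
\E\,\frac{\gamma(A(Y_{-i}))}{\gamma(Q(Y_{-i}))}=\frac{\gamma\{x\mid \operatorname{diam}(x_{-i})\leq 1,\ x_i\in A(x_{-i})\}}{\gamma(K)}.
\end{equation}

\begin{lemma}
\label{lem:random}
For all $i,j$ and all $\delta>0$:
\begin{enumerate}
\item[(a)] $\E\,|T(Q(Y_{-i}))-T(Q(Y_{-j}))|^2\leq 8\log\Lambda$;
\item[(b)] $\E\log\big(\gamma(Q_{1+2\delta}(Y_{-i}))/\gamma(Q(Y_{-i}))\big)\leq 4\delta n$;
\item[(c)] $\E|Y_i|\leq\sqrt n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By symmetry we may take $i=1$ and $j=2$. Let $A=Q(Y_3,\ldots,Y_k)$. By~\eqref{eq:ratio}, the ratio $\gamma(A)/\gamma(Q(Y_{-1}))$ has mean $\Lambda$. Lemma~\ref{lem:barycenter}(a) and Jensen's inequality give
\[\E\,|T(Q(Y_{-1}))-T(A)|^2\leq 2\log\Lambda.\]
The same holds for $Y_{-2}$, and the triangle inequality in $L^2$ gives (a).

(b) For a vector $r=(r_{ab})$ indexed by the pairs, let $V(r)$ be the Gaussian measure of the set where $\|x_a-x_b\|\leq r_{ab}$ for all $a\neq b$. These constraints are jointly convex in $(x,r)$, so $V$ is log-concave by Pr\'ekopa's theorem~\cite{Pr73}. It is also invariant under permutations of the points. Let $\mathbf 1$ be the all-one vector and $\sigma^i$ the indicator of the pairs containing $i$. The average of $\sigma^1,\ldots,\sigma^k$ is $\frac2k\mathbf 1$, so
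\[V(\mathbf 1+2\delta\sigma^i)\leq V\big((1+4\delta/k)\mathbf 1\big)\leq(1+4\delta/k)^{nk}\gamma(K)\leq e^{4\delta n}\gamma(K).\]
The second inequality holds because $\phi(\lambda x)\leq\phi(x)$ for $\lambda\geq 1$. Now apply~\eqref{eq:ratio} and Jensen's inequality.

(c) Under $\gamma$ the centroid is independent of the differences, and $K$ restricts only the differences. So the centroid $\bar Y$ is a centered Gaussian vector with covariance $I/k$. Since $\|Y_i-\bar Y\|\leq1$, we get $\E|Y_i|\leq\sqrt{n/k}+\sqrt n/2\leq\sqrt n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gain}}
Set
\[\tau=\lceil k\log(4k)\rceil,\qquad\delta=\frac1\tau,\qquad\eta=\Big(\frac{e^{-20}}{40R}\Big)^2,\qquad\rho=\tfrac12\eta\delta\sqrt n.\]
It suffices to show that $128\,\tau\log\Lambda>\rho^2$. Suppose that this fails.

\smallskip
\noindent\emph{Step 1: resampling.}
Define a Markov chain $Y^0,\ldots,Y^\tau$ as follows. The tuple $Y^0$ has law $\gamma_K$. At step $s$, choose an index $i_s$ uniformly and independently, let $W_s=Y^{s-1}_{-i_s}$, and replace the point with index $i_s$ by a new point $y_s$ with law $\gamma_{Q(W_s)}$. Conditionally on the indices, every $Y^s$ has law $\gamma_K$.

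Let $\Theta(Y)=T(Q(Y_{-1}))=\E[Y_1\mid Y_{-1}]$. Since $Y^0_{-i_1}=Y^1_{-i_1}$, two applications of Lemma~\ref{lem:random}(a) give
\[\E\,|\Theta(Y^1)-\Theta(Y^0)|^2\leq 32\log\Lambda.\]
The transition operator $\mathcal P$ on $L^2(\gamma_K)$ is an average of conditional expectations. It is therefore self-adjoint with spectrum in $[0,1]$, and so $I-\mathcal P^\tau\leq\tau(I-\mathcal P)$. This is Ball's Markov type argument~\cite{Ba92}, and it yields
\begin{equation}
\label{eq:drift}
\E\,|\Theta(Y^\tau)-\Theta(Y^0)|^2=2\langle(I-\mathcal P^\tau)\Theta,\Theta\rangle\leq 32\,\tau\log\Lambda\leq\rho^2/4.
\end{equation}

Next consider the non-negative random variable
\[L=\sum_{s=1}^\tau\left(\log\frac{\gamma(Q_{1+2\delta}(W_s))}{\gamma(Q(W_s))}+\frac{\delta\sqrt n}{2}\,|y_s|+\frac{\delta^2n}{8}\right).\]
By Lemma~\ref{lem:random}(b) and (c), $\E L\leq5\tau\delta n=5n$. Each of the following events fails with probability at most $1/4$:
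\begin{enumerate}
\item[(i)] every index occurs among $i_1,\ldots,i_\tau$;
\item[(ii)] $|\Theta(Y^\tau)-\Theta(Y^0)|\leq\rho$;
\item[(iii)] $L\leq 20n$.
\end{enumerate}
Indeed, (i) fails with probability at most $ke^{-\tau/k}$, and for the other two we use Markov's inequality. We may therefore fix $Y^0$ and the indices so that (i) holds, and so that (ii) and (iii) hold together with conditional probability at least $1/4$.

\smallskip
\noindent\emph{Step 2: translating the new points.}
With these choices fixed, any $y=(y_1,\ldots,y_\tau)\in(\R^n)^\tau$ determines the tuples $W_s(y)$ and a final tuple $Y^\tau(y)$ by successive replacement. Note that $W_s(y)$ depends only on $y_1,\ldots,y_{s-1}$. For $r\geq1$ let
\[p_r(y)=\prod_{s=1}^\tau\frac{\phi(y_s)\,\mathbf 1[y_s\in Q_r(W_s(y))]}{\gamma(Q_r(W_s(y)))},\]
where a factor with zero denominator is read as zero. Integrating over $y_\tau,\ldots,y_1$ in turn gives $\int p_r\leq 1$. The function $p_1$ is the conditional density of the new points. Let $\Omega$ be the set of $y$ with $p_1(y)>0$ that satisfy (ii) and (iii), so that $\int_\Omega p_1\geq1/4$.

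Let $y\in\Omega$ and $v\in\delta B$, and write $y+v=(y_1+v,\ldots,y_\tau+v)$. Each point of $W_s(y+v)$ is the corresponding point of $W_s(y)$, moved by either $0$ or $v$. Therefore
\[y_s+v\in Q_{1+\delta}(W_s(y+v))\qquad\text{and}\qquad Q(W_s(y))\subset Q_{1+\delta}(W_s(y+v))\subset Q_{1+2\delta}(W_s(y)).\]
Moreover $\phi(y_s+v)\geq\phi(y_s)\exp(-|y_s||v|-|v|^2/2)$, and $|v|\leq\delta\sqrt n/2$. It follows that
\[p_{1+\delta}(y+v)\geq e^{-L}p_1(y)\geq e^{-20n}p_1(y).\]
Integrating and using~\eqref{eq:consequences}, we obtain
\begin{equation}
\label{eq:lower}
J:=\int_{\delta B}\int_\Omega p_{1+\delta}(y+v)\,dy\,dv\ \geq\ \frac14\,e^{-20n}\Big(\frac\delta R\Big)^n.
\end{equation}

\smallskip
\noindent\emph{Step 3: recovering the translation.}
Substituting $y'=y+v$ gives
\[J=\int p_{1+\delta}(y')\,\vol\{v\in\delta B\mid y'-v\in\Omega\}\,dy'.\]
Fix $y'$ for which this set of vectors $v$ is non-empty, and let $A=Q(Y^\tau(y')_{-1})$. By (i), every point of the final tuple is a new point. So $Y^\tau(y'-v)$ is the translate of $Y^\tau(y')$ by $-v$. Thus $A$ is a convex body contained in a translate of $B$, and condition (ii) for $y'-v$ reads
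\[|T(A-v)-\Theta(Y^0)|\leq\rho.\]
By Lemma~\ref{lem:barycenter}(b) and the symmetry of $B$, the vectors $v\in\delta B$ with this property form a set of volume at most $(10\delta\sqrt\eta)^n$. Hence
\[J\leq(10\delta\sqrt\eta)^n=4^{-n}e^{-20n}\Big(\frac\delta R\Big)^n,\]
which contradicts~\eqref{eq:lower}. \qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:equilateral}}
\label{sec:proofs}

By Section~\ref{sec:gain}, at the cost of halving the dimension and changing $C$, we may assume that $X=\R^n$ satisfies~\eqref{eq:position}. We index the points by $G$ again, so that $K=\{x\in X^G\mid D(x)\leq1\}$. For $g\neq0$ let
\[K^g=\{x\in X^G\mid D_{g'}(x)\leq 1\text{ for all }g'\notin\{0,g\}\}.\]
This set is closed, convex and $G$-invariant. It is obtained from $K$ by releasing a perfect matching. Hence its measure $\kappa=\gamma(K^g)$ does not depend on $g$, and $\kappa\geq\Lambda\gamma(K)$. Since $k\geq4$, the triangle inequality gives $D\leq2$ on $K^g$.

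\subsection{Transport Maps}
We use the following theorem. Existence and uniqueness are due to Brenier and McCann~\cite{Bre91,Mc95}, the Jacobian equation is in~\cite{Mc97}, and the Lipschitz bound is Caffarelli's contraction theorem~\cite{Ca00} (see also~\cite{CE02}).

\begin{theorem}
\label{thm:transport}
Let $A\subset\R^N$ be closed and convex with non-empty interior. There is a unique continuous map $\Phi\colon\R^N\rightarrow A$ which is the gradient of a convex function and pushes $\gamma$ forward to $\gamma_A$. It is $1$-Lipschitz for the Euclidean norm, and $\phi(\Phi(u))\det\Phi'(u)=\gamma(A)\phi(u)$ for almost every $u$.
\end{theorem}

Let $\Phi_g\colon X^G\rightarrow K^g$ be this map for $A=K^g$. The group $G$ acts orthogonally and preserves $K^g$, so $\Phi_g$ is equivariant by uniqueness. For $t\in\Delta$ put $\Phi_t=\sum_gt_g\Phi_g$. The next lemma is the computation in McCann's transport proof of the Pr\'ekopa--Leindler inequality (compare~\cite{Mc97}).

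\begin{lemma}
\label{lem:spread}
For every $t\in\Delta$ and every Borel set $A\subset X^G$, we have $\gamma(\Phi_t^{-1}(A))\leq\gamma(A)/\kappa$.
\end{lemma}

\begin{proof}
At almost every $u$, all of the matrices $\Phi_g'(u)$ exist, are symmetric and positive definite, and satisfy the Jacobian equation. The density $\phi$ is log-concave, and so is the determinant on positive definite matrices. At such points, therefore,
\[\phi(\Phi_t(u))\det\Phi_t'(u)\geq\prod_g\big(\phi(\Phi_g(u))\det\Phi_g'(u)\big)^{t_g}=\kappa\,\phi(u).\]
Since $\Phi_t$ is the gradient of a convex function, its fibers are convex. A point where $\Phi_t'$ is invertible is thus the only point of its fiber. So $\Phi_t$ is injective on a set of full measure. Integrating the inequality over $\Phi_t^{-1}(A)$ and applying the area formula for Lipschitz maps proves the lemma.
\end{proof}

\subsection{A Gaussian Field on the Product}
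For $z=(z_1,\ldots,z_\ell)\in E$ consider the unit vector
\[\zeta(z)=\bigotimes_{j=1}^\ell\frac{(1,z_j)}{\sqrt2}\in\R^q,\qquad q=\prod_{j=1}^\ell(n_j+2).\]
As $(1,z_j)$ is orthogonal to $(1,-z_j)$, the vectors $\zeta(a\cdot z)$ with $a\in G$ are orthonormal. Let $\Xi$ be an $n\times q$ matrix with independent standard Gaussian entries, and set
\[u(z)=\big(\Xi\,\zeta(a\cdot z)\big)_{a\in G}\in X^G.\]
The map $u$ is equivariant. For each fixed $z$, the vector $u(z)$ has law $\gamma$.

\begin{proposition}
\label{prop:family}
If $n\geq Ck^4(k+m)\log^9n$ with $C$ sufficiently large, then with positive probability $x(z,t)=\Phi_t(u(z))$ is an admissible family.
\end{proposition}

\begin{proof}
The map is continuous, and (A1) holds because $u$ and the $\Phi_g$ are equivariant. If $t_g=0$, then $x(z,t)$ is a convex combination of points from sets $K^{g'}$ with $g'\neq g$. Each such point satisfies $D_g\leq1$, which gives (A2).

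It remains to obtain (A3). For fixed $(z,t)$, Lemma~\ref{lem:spread} gives
\begin{equation}
\label{eq:point}
\Prob\Big[D(x(z,t))\leq1+\frac1{nk}\Big]\leq\frac{\gamma\big((1+\frac1{nk})K\big)}{\kappa}\leq\Big(1+\frac1{nk}\Big)^{nk}\frac{\gamma(K)}{\kappa}\leq\frac e\Lambda.
\end{equation}

Give $E\times\Delta$ the metric $\sum_j|z_j-z_j'|+\sum_g|t_g-t_g'|$. With probability at least $3/4$, the Hilbert--Schmidt norm of $\Xi$ is at most $2\sqrt{nq}$. Changing one tensor factor at a time shows that on this event
\[|u(z)-u(z')|\leq2\sqrt{knq}\,\sum_j|z_j-z_j'|.\]
Each $\Phi_t$ is $1$-Lipschitz, and $D(x)\leq4R|x|$ by~\eqref{eq:consequences}. Also $D\leq 2$ on each $K^g$, so
\[D(\Phi_t(u)-\Phi_{t'}(u))\leq2\sum_g|t_g-t_g'|.\]
On this event, then, the function $(z,t)\mapsto D(x(z,t))$ is Lipschitz with constant $\lambda=8R\sqrt{knq}$.

Let $\varepsilon=1/(nk\lambda)$. The space $E\times\Delta$ lies in a ball of radius $\ell+1$ in a normed space of dimension $d(k-1)+\ell+k-1\leq2kd$. It therefore has an $\varepsilon$-net $\mathcal N$ with
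\[|\mathcal N|\leq\big(3(\ell+1)/\varepsilon\big)^{2kd}.\]
Our hypothesis gives $q\leq n^\ell$ and $\ell\leq\log_2n$, so $\log|\mathcal N|\leq C_1k(k+m)\log^2n$ for an absolute constant $C_1$. On the other hand, Proposition~\ref{prop:gain} and~\eqref{eq:position} give
\[\log\Lambda\geq\frac{c_1n}{k^3\log^7n}\geq c_1C\,k(k+m)\log^2n\]
for an absolute constant $c_1>0$. If $C$ is large enough, then $e|\mathcal N|/\Lambda\leq1/4$.

By~\eqref{eq:point} and the union bound, with probability at least $1/2$ the Lipschitz estimate holds and $D(x(z,t))>1+1/(nk)$ throughout $\mathcal N$. In that case $D(x(z,t))>1$ on all of $E\times\Delta$.
\end{proof}

\subsection{Conclusion of the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:family} provides an admissible family. By Proposition~\ref{prop:BU}, its test map $(F,\psi)$ takes the value $(0,o)$. Proposition~\ref{prop:reduction} then gives the required points.
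\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equilateral}]
For large $n$, let $k$ be the largest power of two not exceeding $n^{1/5}/\log^2n$. Then $k\geq4$ and
\[Ck^4(k+1)\log^9n\leq 2Cn/\log n\leq n.\]
Apply Theorem~\ref{thm:main} with $m=1$ and $f(x)=\|x\|$. For the finitely many remaining values of $n$, two points suffice once $c$ is small enough.
\end{proof}

\end{document}
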